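# Submodular Maximization over Totally Unimodular Systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** Totally unimodular systems are the standard example of constraints under which linear optimization is easy. We show that they also allow for approximating monotone submodular maximization. Over the integer points of any such system of size $n$, down-closed or not, we find an $\Omega(1/\log^{11} n)$-approximation in quasi-polynomial time. The best previous guarantee of this generality was roughly $1/\sqrt n$. Under known complexity assumptions, a constant factor is impossible already for bipartite perfect matchings.

The main new ingredient is a rounding procedure for the cuts of a partial order. On its own, it gives a polynomial-time $\Omega(1/\log^4 n)$-approximation over stable matchings, minimum $s$-$t$ cuts, and antichains.

Finally, efficient linear optimization alone does not suffice, even for explicit constraints. We construct down-closed families with polynomial-time exact linear optimization over which an $n^{-1/4+\epsilon}$-approximation for submodular maximization is NP-hard. This answers a question of Bruggmann and Zenklusen.

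## 1 Introduction

We study constrained submodular function maximization,
$$\max_{F\in\mathcal F} f(F), \tag{CSFM}$$
where $\mathcal F\subseteq 2^E$ and $f\colon 2^E\to\mathbb R_{\ge0}$ is given by a value oracle. Throughout, $f$ is monotone and submodular with $f(\emptyset)=0$. Thus the marginal value $f(S\mid B):=f(S\cup B)-f(B)$ is non-negative and does not increase as $B$ grows. We write $\mathsf{OPT}$ for the optimal value.

Linear objectives are the simplest special case of CSFM. A basic question is for which families $\mathcal F$ the tractability of this case extends, approximately, to all of CSFM.

### 1.1 Background

The multilinear extension of $f$ can be maximized within a factor $1-1/e$ over any polytope that admits linear optimization [4]. The resulting point can be rounded for matroids and for many down-closed families [4, 8]. For bipartite perfect matchings, however, this relaxation has integrality gap $\Omega(\sqrt{|E|})$ [12].

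Bruggmann and Zenklusen [3] investigated the general relation between the two problems. They showed that local optima with respect to polyhedral adjacency are $1/2$-approximations. They also showed that polynomially many calls to a linear optimization oracle cannot beat a ratio of roughly $|E|^{-1/2}$, and they asked for such a separation with an explicitly given family. Their bound is nearly tight: approximating $f$ by the square root of a linear function [16] gives the ratio $\Omega(1/(\sqrt{|E|}\log|E|))$ whenever linear optimization is possible.

Much more is known for paths and matchings. Chekuri and Pál [6] gave a logarithmic approximation in quasi-polynomial time for submodular orienteering, that is, for walks in a digraph. Rohwedder and Zenklusen [24] developed an LP-based method for this problem; see also [23]. Chekuri, Rohwedder, Singer, Vondrák, and Zenklusen [7] obtained a quasi-polynomial $\Omega(1/\log n)$-approximation for common bases of two matroids. They also ruled out a quasi-polynomial $\omega(\log\log n/\log n)$-approximation for bipartite perfect matchings, assuming the projection games conjecture and $\mathsf{NP}\not\subseteq\bigcap_{\epsilon>0}\mathsf{ZPTIME}(2^{n^\epsilon})$.

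Paths and bipartite matchings are flows. By Seymour's theorem [25], totally unimodular systems are assembled from flows, from their duals (cuts and potentials), and from one sporadic example. For the dual class, and hence for totally unimodular systems in general, we know of no previous guarantee better than a polynomial factor.

### 1.2 Main results and techniques

Our main result covers every totally unimodular system, and it allows auxiliary variables.

**Theorem 1.** *Let $A$ be a totally unimodular matrix with $n$ rows and columns in total, and let $b$ be integral. Let $E$ be a set of coordinates on which $Az\le b$ implies $0\le z_e\le1$, and suppose that*
$$\mathcal F=\big\{\{e\in E\mid z_e=1\}\ \big|\ Az\le b,\ z\text{ integral}\big\}$$
*is non-empty. There is a randomized algorithm that finds, with high probability, an $\Omega(1/\log^{11}n)$-approximation for CSFM in time $n^{O(\log^2 n)}$.*

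Running times omit polynomial factors in the encoding lengths of $b$ and of the values of $f$. We have not optimized the exponent $11$. By the hardness result of [7], and under its assumptions, the loss must be at least nearly logarithmic.

The core of the proof concerns the following constraint. Let $(V,\preceq)$ be a partial order with distinct least and greatest elements $\hat0$ and $\hat1$. A *height function* is an order-preserving map $x\colon V\to[0,1]$ with $x(\hat0)=0$ and $x(\hat1)=1$. A *cut* is a height function with values in $\{0,1\}$. Given a collection of *arcs* $(u,v)$ with $u\prec v$, let $\delta(w)$ be the set of arcs with $w(u)=0$ and $w(v)=1$.

**Theorem 2.** *Let $E$ be a collection of arcs, $\mathcal F=\{\delta(w)\mid w\text{ is a cut}\}$, and $n=|V|+|E|$. There is a randomized polynomial-time algorithm that finds, with high probability, an $\Omega(1/\log^4 n)$-approximation for CSFM.*

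As we explain in Section 3.3, this covers stable matchings, minimum $s$-$t$ cuts, and antichains.

The usual way to round a height function $x$ is to apply one random threshold to all elements. This preserves marginals, but the choices are too correlated for a submodular objective. Instead, we perturb $x$ and then draw the threshold digit by digit, with different clusters of elements drawing their digits independently. The perturbation ensures that the independent digits never violate the order. It also ensures that each cluster lies between two elements whose $x$-values are close. A cut that uses an arc inside the cluster must separate these two elements, which is a linear condition. Hence, if the rounding performs badly, we obtain a linear inequality separating $x$ from the optimum.

Seymour's decomposition nests flows and cuts inside each other, so a constant-factor loss per level would lead to a polynomial loss overall. Our rounding avoids this. It preserves marginals up to a factor $1-\epsilon$, and its other losses add up across levels.

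Several of our tools have precedents. Rounding on trees goes back to [15] and, for submodular objectives, to [5]. Lemmas 4 and 5 are a version of the round-or-cut approach that Rohwedder and Zenklusen [24] use for orienteering. Splitting walks at midpoints is from [6], and linear programs indexed by paths in a recursion appear in [1, 2]. Lemma 6 uses the sampling of reachability sets from [9] and the grouping of elements by down-set size, as in [14]. Our contributions are the rounding of cuts and its combination with Seymour's decomposition.

Our last result answers the question from [3] with a polynomial factor, assuming only $\mathsf P\ne\mathsf{NP}$.

**Theorem 3.** *For every $\epsilon>0$, there is a class of explicitly given down-closed families for which membership and exact linear optimization take polynomial time, but for which an $n^{-1/4+\epsilon}$-approximation for CSFM is NP-hard. Here $n=|E|$, and $f$ is the rank function of a partition matroid.*

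### 1.3 Organization of the paper

Section 2 shows how a rounding procedure yields separating inequalities. Theorems 2, 1, and 3 are proved in Sections 3, 4, and 5, respectively. Appendix A derives the form of Seymour's decomposition that we use.

## 2 Preliminaries

We use one standard consequence of the convexity and monotonicity of the Lovász extension [20]. If a random set $S$ contains each element of $R$ with probability at least $1/\gamma$, then
$$\mathbb E f(S)\ge f(R)/\gamma. \tag{1}$$
We discard from $E$ all elements that lie in no feasible set. Then $\max_e f(\{e\})\le\mathsf{OPT}\le f(E)\le n\max_e f(\{e\})$.

A *sampling tree* is a rooted tree whose inner nodes are AND nodes or OR nodes, and in which some leaves carry a label. A *run* from a node proceeds downward with independent random choices. An AND node continues at all its children. An OR node continues at no more than one child, according to given probabilities. The *output* of the run is the set of labels reached. We write $\Pr[\nu]$ for the probability that a run from the root reaches $\nu$. The *depth* is the largest number of nodes on a downward path.

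**Lemma 4.** *Consider a sampling tree of depth at most $D$ with labels in $E$, and let $R$ be the output of a run from the root. One can sample numbers $y_\nu\ge0$ such that:*

1. *For every node set $\mathcal U$ closed under taking ancestors, the set of labels in $\mathcal U$ has value at most $\sum_{\nu\in\mathcal U}y_\nu$.*
2. *$\sum_\nu\Pr[\nu]\,\mathbb E y_\nu\le D\cdot\mathbb E f(R)$.*

*Proof.* For each node $\nu$, let $R_\nu$ be the output of an independent run from $\nu$. Let $B_\nu$ be the union of the sets $R_\mu$ over all proper ancestors $\mu$ of $\nu$, and set $y_\nu=f(R_\nu\mid B_\nu)$. Adding the sets $R_\nu$, $\nu\in\mathcal U$, in order of depth and using submodularity proves the first claim.

For the second claim, we show that every inner node $\mu$ satisfies
$$\sum_{\nu\text{ child of }\mu}\Pr[\nu]\,\mathbb E y_\nu\le\Pr[\mu]\,\mathbb E y_\mu .$$
If $\mu$ is an OR node, this follows from $y_\nu\le f(R_\nu\mid B_\mu)$. If $\mu$ is an AND node with children $\nu_1,\nu_2,\dots$, write $R_\mu=R'_1\cup R'_2\cup\cdots$, where $R'_i$ is an independent copy of $R_{\nu_i}$. Then
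$$\mathbb E y_\mu=\sum_i\mathbb E f\Big(R_{\nu_i}\,\Big|\,B_\mu\cup\bigcup_{j<i}R'_j\Big)\ge\sum_i\mathbb E f(R_{\nu_i}\mid B_\mu\cup R_\mu)=\sum_i\mathbb E y_{\nu_i}.$$
Thus each level of the tree contributes at most as much as the root, which contributes $\mathbb E f(R)$. ∎

**Lemma 5.** *Let $Q$ be a polytope given by explicit inequalities. Let $x^*\in Q$ and $T\subseteq E$ be unknown, with $f(T)\ge\mathsf{OPT}/2$. Suppose that for each $x\in Q$ we can construct a sampling tree of depth at most $D$, and an affine function $\ell_\nu$ for each node, such that:*

- *(a) $0\le\ell_\nu(x)\le\kappa\Pr[\nu]$ for every node $\nu$.*
- *(b) There is a random node set $\mathcal U$, closed under taking ancestors, whose labels always include $T$, and which satisfies $\Pr[\nu\in\mathcal U]\le\ell_\nu(x^*)$ for every $\nu$.*

*Assume that the encoding lengths of the $\ell_\nu$ are bounded independently of $x$. Then we can compute $O(\log n)$ points of $Q$, in time polynomial in the sizes of these objects, with the following guarantee. With high probability, the tree of one of the points has an output $R$ with $f(R)\ge\mathsf{OPT}/(16\kappa D)$ with probability at least $1/(16\kappa Dn)$.*

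*Proof.* By trying $O(\log n)$ values, we may assume that we know $\Gamma\in(\mathsf{OPT}/4,\mathsf{OPT}/2]$. Run the ellipsoid method [17] on $Q$. At a point $x\in Q$, sample $y$ as in Lemma 4 and put $\ell=\sum_\nu y_\nu\ell_\nu$. By (b) and Lemma 4, we always have $\ell(x^*)\ge f(T)\ge\Gamma$. If $\ell(x)<\Gamma$, return $\ell\ge\Gamma$ as a separating inequality. If polynomially many independent trials fail to give such an inequality, accept $x$.

The point $x^*$ is never cut off, so the method must accept some point. If $\mathbb E f(R)\le\Gamma/(2\kappa D)$ at $x$, then $\mathbb E\ell(x)\le\Gamma/2$ by (a) and Lemma 4. By Markov's inequality, each trial then succeeds with probability at least $1/2$. Hence, with high probability, the accepted point has $\mathbb E f(R)\ge\mathsf{OPT}/(8\kappa D)$. The claim follows because $f(R)\le n\cdot\mathsf{OPT}$. ∎

## 3 Rounding the cuts of a partial order

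In this section, the partial order has at most $n$ elements and at most $n$ arcs.

### 3.1 Stretching a height function

We first split a partial order into few layers, so that comparable elements of a layer share a lower and an upper bound.

**Lemma 6.** *There is an integer $H=O(\log^2n)$ with the following property. For every partial order $W$ on at most $n$ elements, one can compute in expected polynomial time an order-preserving map $\rho\colon W\to\{0,\dots,H-1\}$ and* pivots *$a^-(v)\preceq v\preceq a^+(v)$ in $W$, such that comparable elements with the same value of $\rho$ have the same pivots.*

*Proof.* Let $W_v=\{u\in W\mid u\preceq v\}$ and $\tau(v)=\lfloor\log_2|W_v|\rfloor$. For each $\tau$, let $C_\tau$ contain each element independently with probability $\min\{1,C2^{-\tau}\log n\}$, where $C$ is a large constant. By Chernoff bounds, there is an integer $M=O(\log n)$ such that, with high probability,
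$$1\le|W_v\cap C_{\tau(v)}|\le M\qquad\forall v\in W.$$
We resample until this holds. The map
$$\rho^-(v)=M\tau(v)+|W_v\cap C_{\tau(v)}|$$
is order-preserving. If $u\preceq v$ and $\rho^-(u)=\rho^-(v)$, then $\tau(u)=\tau(v)$ and $W_u\cap C_{\tau(u)}=W_v\cap C_{\tau(v)}$. Let $a^-(v)$ be the first element of $W_v\cap C_{\tau(v)}$ in a fixed numbering of $W$.

Define $\rho^+$ and $a^+$ in the same way for the reversed order. Then $\rho^--\rho^+$, shifted by a constant, has the required properties. ∎

Fix positive integers $k$ and $1/\epsilon\ge2$, and set
$$q=\lceil\log_2n\rceil,\qquad K=\frac{3H(q+1)}{\epsilon},\qquad\eta_i=\frac1{2^ikK}\quad(0\le i\le q).$$

**Lemma 7.** *Given a height function $x$, one can compute a height function $h$ and successively finer partitions $\mathcal P_0=\{V\},\mathcal P_1,\dots,\mathcal P_q$ of $V$ such that:*

1. *$|h(v)-x(v)|\le\epsilon/k$ for all $v$.*
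2. *If $u\prec v$, and $i=i(u,v)$ is the largest index for which $u$ and $v$ share a part of $\mathcal P_i$, then*
$$h(v)-h(u)\ge(1-\epsilon)\big(x(v)-x(u)\big)+3\eta_i .$$
3. *For $i\ge1$, each part $U\in\mathcal P_i$ has pivots $a^-,a^+$ with $a^-\preceq u\preceq a^+$ for all $u\in U$ and $x(a^+)-x(a^-)\le2K\eta_i$.*

*Proof.* For $i<q$, divide $[0,1]$ into half-open windows of length $1/(2^ik)$, with the last one closed. Apply Lemma 6 separately to the elements whose $x$-values lie in each window. If the window of $v$ starts at $t$, put
$$g_i(v)=t+\frac{\rho(v)}{2^ikH}.$$
Obtain $\mathcal P_{i+1}$ by refining $\mathcal P_i$ according to the pair of pivots. Both pivots lie in one window, of length $2K\eta_{i+1}$, which gives the third property.

For $i=q$, use the same formula with windows of length $1/k$. Here $\rho$ numbers the elements of each window along a linear extension, starting from $0$. The numbers are smaller than $2^qH$.

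Finally, reset $g_i(\hat0)=0$ and $g_i(\hat1)=1$ for all $i$, which creates no new ties. Each $g_i$ is a height function within $1/k$ of $x$, and its values are multiples of $1/(2^ikH)$. Moreover, $g_i(u)\ne g_i(v)$ whenever $u\prec v$ and $i=i(u,v)$. For $i<q$ this holds because the pivots of $u$ and $v$ differ, and for $i=q$ it holds by construction. Therefore
$$h=(1-\epsilon)x+\frac{\epsilon}{q+1}\sum_{i=0}^qg_i$$
satisfies the first two properties. ∎

### 3.2 The rounding procedure

**Lemma 8.** *Given a height function $x$, one can construct a sampling tree of depth $O(\log n)$ and size polynomial in $n$, $k$, and $1/\epsilon$, whose labels are arcs. Each run also determines a cut $w$, and the following hold.*

1. *Every arc that is reached lies in $\delta(w)$ and is reached through only one leaf.*
2. *For all $u,v\in V$, we have $\Pr[w(u)=0,\ w(v)=1]\le\max\{x(v)-x(u),0\}+2/k$.*
3. *Each arc $\alpha=(u,v)$ labels $n_\alpha\ge1$ leaves. Each of them is reached with probability $(1-\epsilon)(x(v)-x(u))/n_\alpha$.*
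4. *Every other node $\mu$ is either* high, *meaning $\Pr[\mu]\ge1/(kK)$, or has pivots $a^-\preceq a^+$ with $x(a^+)-x(a^-)\le2K\Pr[\mu]$. In the latter case, $a^-\preceq u\prec v\preceq a^+$ for every arc $(u,v)$ that labels a leaf below $\mu$.*

*Proof.* Apply Lemma 7. An *$i$-cell* is an interval $[t\eta_i,(t+1)\eta_i]\subseteq[0,1]$ with $t$ integral. For an arc $\alpha=(u,v)$ with $i=i(u,v)$, let $n_\alpha$ be the number of $i$-cells contained in $[h(u),h(v)]$. By Lemma 7,
$$n_\alpha\ge1+(1-\epsilon)\big(x(v)-x(u)\big)/\eta_i .$$

The tree has an AND node $(U,J)$ for each $i$, each part $U\in\mathcal P_i$, and each $i$-cell $J$. The root is an OR node that picks a uniformly random $0$-cell $J$ and continues at $(V,J)$. A node $(U,J)$ of level $i$ has two kinds of children.

- If $i<q$, then for each part $U'\subseteq U$ of $\mathcal P_{i+1}$ there is an OR node. It picks a uniformly random half $J'$ of $J$ and continues at $(U',J')$.
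- For each arc $\alpha=(u,v)$ with $u,v\in U$, $i(u,v)=i$, and $J\subseteq[h(u),h(v)]$, there is an OR node. It continues to a leaf labeled $\alpha$ with probability $(1-\epsilon)(x(v)-x(u))/(n_\alpha\eta_i)$.

A run assigns one uniformly distributed $i$-cell to each part of $\mathcal P_i$, so $\Pr[(U,J)]=\eta_i$. This gives the third property. The fourth follows from Lemma 7: the root and the nodes reached with probability $\eta_0$ are high, and every other node uses the pivots of its part $U$ or $U'$.

Let $\theta_v$ be the midpoint of the $q$-cell assigned to the part containing $v$. Set $w(v)=1$ if and only if $h(v)>\theta_v$. Then $w(\hat0)=0$ and $w(\hat1)=1$. If $u\prec v$ and $i=i(u,v)$, then $\theta_u$ and $\theta_v$ lie in the interior of a common $i$-cell. Hence $\theta_v-\theta_u<\eta_i\le h(v)-h(u)$, so $w(u)=1$ implies $w(v)=1$. Thus $w$ is a cut. If the arc $(u,v)$ is reached, then this common cell lies in $[h(u),h(v)]$, which gives the first property.

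Finally, all thresholds lie in one $0$-cell. If $w(u)=0$ and $w(v)=1$, this cell starts below $h(v)$ and ends above $h(u)$. That has probability at most $\max\{h(v)-h(u)+2\eta_0,0\}$. The second property follows since $2\epsilon/k+2\eta_0\le2/k$. ∎

*Proof of Theorem 2.* Let $Q$ be the polytope of height functions, let $x^*$ be an optimal cut, and let $T=\delta(x^*)$. For $x\in Q$, use Lemma 8 with $k=1$ and $\epsilon=1/2$. Define $\ell_\nu(x)$ to be $(x(v)-x(u))/n_\alpha$ for a leaf labeled $\alpha=(u,v)$, to be $1$ for a high node, and to be $x(a^+)-x(a^-)$ for every other node. Condition (a) of Lemma 5 holds with $\kappa=2K=O(\log^3n)$.

For (b), choose a uniformly random leaf for each arc of $T$. Let $\mathcal U$ consist of these leaves and their ancestors. If a node with pivots lies in $\mathcal U$, then $x^*(a^-)=0$ and $x^*(a^+)=1$, so (b) holds.

We apply Lemma 5 with $D=O(\log n)$, run each resulting tree polynomially often, and return the best set $\delta(w)$. ∎

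### 3.3 Applications

**Corollary 9.** *There are randomized polynomial-time $\Omega(1/\log^4n)$-approximations for CSFM over the antichains of a partial order, the edge sets of the minimum $s$-$t$ cuts of a network with positive capacities, and the stable matchings of a stable marriage instance.*

*Proof.* For antichains, replace each element $e$ by an arc $(e^-,e^+)$. Impose $e^+\prec g^-$ whenever $e<g$, and add $\hat0$ and $\hat1$. The sets $\delta(w)$ are exactly the antichains.

For minimum cuts, fix a maximum flow. Impose $s\preceq v\preceq t$ for all $v$, and $u\preceq v$ for each residual edge $(v,u)$. After identifying equivalent vertices, the cuts of this order are the minimum cuts [22]. Only edges carrying flow can be cut, and their endpoints are comparable.

Stable matchings correspond to the down-sets of the rotation poset [19]. A stable pair is the arc from the rotation that creates it to the rotation that destroys it. We use $\hat0$ and $\hat1$, respectively, if there is no such rotation. ∎

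## 4 Totally unimodular systems

A subspace is *regular* if it is the kernel of a totally unimodular matrix. Equivalently, each of its nonzero vectors of minimal support is a multiple of a $\{0,\pm1\}$-vector, called a *circuit vector*. A vector is *conformal* to $z$ if each of its nonzero entries has the same sign as the corresponding entry of $z$. In a regular space, every vector is a non-negative combination of circuit vectors conformal to it. For integral vectors, the coefficients can be chosen integral.

### 4.1 Allowing congestion

Fix an integral solution $z^0$ of $Az\le b$, and let $S_0$ be its feasible set. The space $L=\{(z,Az)\}\subseteq\mathbb R^n$ is regular. Call each pair $\beta=(j,\sigma)\in[n]\times\{+,-\}$ a *terminal*, and define capacities as follows:

- For $e\in E$, let $c(e,+)=1-z^0_e$ and $c(e,-)=z^0_e$.
- For each row $i$, let $c(i,+)=\min\{n,(b-Az^0)_i\}$.
- All other capacities equal $n$.

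The polytope $P=\{z\in L\mid -c(j,-)\le z_j\le c(j,+)\ \forall j\}$ is integral. Each of its integral points describes a change to $z^0$ that preserves feasibility.

A *load* is a non-negative vector $\xi$ indexed by the terminals. It is *balanced* if the vector with entries $\xi(j,+)-\xi(j,-)$ lies in $L$.

**Lemma 10.** *Let $R\subseteq E\setminus S_0$ and $\gamma\ge1$. Given a balanced load $\xi\le\gamma c$ with $\xi(e,+)\ge1$ for all $e\in R$, one can find $S\in\mathcal F$ with $f(S)\ge f(R)/\gamma$ in polynomial time.*

*Proof.* The vector with entries $(\xi(j,+)-\xi(j,-))/\gamma$ lies in $P$. It is at least $1/\gamma$ on $R$, because $c(e,-)=0$ there. Write it as a convex combination of vertices of $P$, and take the best resulting set. The bound follows from (1). ∎

Let $T$ be the set of elements of an optimal solution that are not in $S_0$. We may assume $f(T)\ge\mathsf{OPT}/2$, since otherwise $S_0$ is good enough. Decompose the change from $z^0$ to that optimal solution into conformal circuit vectors of $L$, and keep those that are nonzero on $T$. We call them the *optimal circuits*. There are at most $n$ of them, and their sum lies in $P$.

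### 4.2 A grammar for circuits

The following signed form of Seymour's theorem is proved in Appendix A.

**Lemma 11.** *One can compute in polynomial time a tree whose nodes $p$, called* pieces, *carry regular spaces $L_p\subseteq\mathbb R^{N_p}$ with the following properties.*

1. *Adjacent pieces share at most three elements, and non-adjacent pieces share none. The unshared elements are the coordinates $[n]$ of $L$.*
2. *Each piece is* graphic *($L_p$ consists of the circulations of a connected digraph $G_p$),* cographic *($L_p$ consists of the potential differences along the edges of a connected digraph $G_p$), or* small *(each circuit vector has at most six nonzero entries).*
3. *$L$ consists of the restrictions to $[n]$ of the vectors $\hat z$ on $\bigcup_pN_p$ that satisfy $\hat z|_{N_p}\in L_p$ for all $p$.*
4. *Each circuit vector of $L$ is the restriction of such a vector $\hat z$ that is* simple. *This means that $\hat z$ is zero or a circuit vector on each piece, has at most one nonzero entry on each shared set, and its nonzero pieces are connected through nonzero shared entries.*

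Root the tree. In each piece that has children, call one child with a largest subtree *heavy* and the others *light*. This partitions the tree into heavy paths, and each downward path meets $O(\log n)$ light children.

The *upper set* of a piece is the set shared with its parent, and its *lower set* is the set shared with its heavy child. Either may be empty. A *state* of such a set is the zero vector or a signed unit vector $\pm e_j$ on it. An *arc* of $p$ is a pair $\alpha=(j,\sigma)$, where $\sigma$ is a sign and $j\in N_p$ lies in neither the upper nor the lower set. Its opposite is $\bar\alpha=(j,-\sigma)$. In $G_p$, we view arcs and nonzero states as edges directed according to their signs. The terminals are exactly the arcs with $j\in[n]$.

**Demands.** Take the quotient of $\bigoplus_p\mathbb R^{N_p}$ by the span of all spaces $L_p$ and all vectors $e_j^p+e_j^{p'}$, where $j$ is shared by $p$ and $p'$. Write $[v]_p$ for the class of $v\in\mathbb R^{N_p}$. The *demand* of an arc $\alpha=(j,\sigma)$ of $p$ is $d(\alpha)=\sigma[e_j]_p$. The demand of a load is $d(\xi)=\sum_\beta\xi(\beta)d(\beta)$. By the third property in Lemma 11, a load is balanced if and only if its demand is zero.

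**Available arcs.** Let $\alpha$ be an arc of a cographic piece. If $\alpha$ is a terminal, it is *available* if $c(\alpha)\ge1$, and its *default load* $\xi^0_\alpha$ is its unit vector. Otherwise, its element is shared with a light child. Then $\alpha$ is *available* if some load $\xi^0_\alpha\le\min\{1,c\}$ has demand $d(\alpha)$ and is supported on the subtree of that child. Linear programming decides this and finds such a default load. An arc is *two-sided* if both it and its opposite are available.

**Symbols and productions.** The grammar has the following symbols, each with a demand.

1. The start symbol $\star$ has demand $0$. It has a production $\star\to(I,0,0)$ for each heavy path $I$.

2. Each arc $\alpha=(j,\sigma)$ is a symbol. If it is not a terminal, then $j$ is shared with a light child, which starts a heavy path $I$. The only production is $\alpha\to(I,\sigma e_j,0)$.

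3. Let $I$ be obtained from a heavy path by repeated halving, with first piece $p$ and last piece $p'$. For a state $s$ of the upper set of $p$ and a state $s'$ of the lower set of $p'$, the symbol $(I,s,s')$ has demand $-[s]_p-[s']_{p'}$. If $I$ has halves $I_1,I_2$, the productions are $(I,s,s')\to(I_1,s,s'')(I_2,s'',s')$ for all states $s''$. The next three items treat the case of a single piece $p$.

4. Suppose $p$ is small. Let $v\in L_p$ be zero or a circuit vector, with values $s$ and $s'$ on the upper and lower sets. Then $(p,s,s')$ has a production that lists the arcs of $v$.

5. Suppose $p$ is graphic. For vertices $u,v$ and $0\le i\le i_p:=\lceil\log_2|N_p|\rceil$, there is a walk symbol $\langle u,v,i\rangle$. Its demand is the class of a unit $u$-$v$ flow. The productions are:
   - $\langle u,v,i\rangle\to\langle u,v',i-1\rangle\langle v',v,i-1\rangle$ for each vertex $v'$, if $i\ge1$;
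   - $\langle u,v,0\rangle\to\alpha$ for each arc $\alpha$ from $u$ to $v$, and the empty production if $u=v$;
   - $(p,0,0)\to\langle u,u,i_p\rangle$ for each vertex $u$;
   - $(p,s,s')\to\langle v,u,i_p\rangle$ if exactly one state is nonzero, and it is the edge $(u,v)$;
   - $(p,s,s')\to\langle v,u',i_p\rangle\langle v',u,i_p\rangle$ if $s=(u,v)$ and $s'=(u',v')$.

6. Suppose $p$ is cographic. Then $(p,s,s')$ is called a *cut symbol*. Order the vertices of $G_p$, together with a new least element $\hat0$ and a new greatest element $\hat1$, by the following relations:
   - $u\preceq v$ if $(v,u)$ is an unavailable arc;
   - $u\preceq v\preceq u$ if $uv$ is an edge of the upper or lower set on which the state is zero;
   - $u\preceq\hat0$ and $\hat1\preceq v$ if $s$ or $s'$ is the edge $(u,v)$.

   Take the transitive closure and identify equivalent elements. Each cut $w$ gives a production that lists all arcs $(u,v)$ with $w(u)=0$ and $w(v)=1$. These arcs are available. If $\hat0$ and $\hat1$ are identified, there is no production.

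By the relations defining the quotient, the demands on the right side of each production sum to the demand on the left. There are polynomially many symbols. A downward path in a derivation tree has at most $\Delta=O(\log^2n)$ symbols, of which $O(\log n)$ are cut symbols.

**Lemma 12.** *Each optimal circuit has a derivation from $\star$ whose terminals are its signed nonzero entries, and in which no arc and no cut symbol occurs twice.*

*Proof.* Extend the circuit to a simple vector $\hat z$. Start with the heavy path that contains the highest nonzero piece. Use the values of $\hat z$ as states, and derive the arcs of $\hat z$ in each piece that is visited. By connectivity, every nonzero piece is visited.

In a graphic piece, the arcs and states form a directed cycle or are empty, so the required walks can be derived. In a cographic piece, they come from a $\{0,1\}$-valued potential. Each of its arcs is available, because the terminals derived from that arc form a valid default load. Hence the potential is a cut of the order in item 6. ∎

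### 4.3 The linear program

A *context* is a downward sequence of symbols. A step out of a cut symbol leads to an available arc of its piece. Any other step records a production and a position in it. A context consisting of one symbol is *trivial*. There are $n^{O(\Delta)}$ contexts.

For each context $\pi$ starting at $\star$, we introduce a variable $\lambda_\pi\ge0$, called its *value*. The polytope $Q$ has the following constraints and additional variables.

- **(L1)** If $\pi$ ends in neither a terminal nor a cut symbol, there are variables $\lambda_{\pi,r}\ge0$, one for each production $r$ of its last symbol. They sum to $\lambda_\pi$. Each one-step extension of $\pi$ through $r$ has value $\lambda_{\pi,r}$.
- **(L2)** If $\pi$ ends in a cut symbol, there is an order-preserving function $\varphi_\pi$ with $\varphi_\pi(\hat0)=0$ and $\varphi_\pi(\hat1)=\lambda_\pi$. Each arc $\alpha=(u,v)$ satisfies $\lambda_{\pi\alpha}-\lambda_{\pi\bar\alpha}=\varphi_\pi(v)-\varphi_\pi(u)$, where unavailable arcs have value $0$.
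- **(L3)** For each $\pi$ and each arc or cut symbol $Y$, the extensions of $\pi$ that end in $Y$ have total value at most $\lambda_\pi$.
- **(L4)** We have $\lambda_\star\le n$. For each terminal $\beta$, the contexts ending in $\beta$ have total value at most $c(\beta)$.

For a context $\pi$ that starts at another symbol, define its variables by summing over all contexts from $\star$ that end with $\pi$. These sums also satisfy (L1)–(L3). In particular, each symbol $X$ has a value $\lambda_X$, and $\lambda_X\le n$ for arcs and cut symbols.

The derivations of the optimal circuits define a point $x^*\in Q$. Its $\lambda$-variables count occurrences, and $\varphi_\pi$ is the sum of the cuts used at the occurrences of $\pi$.

Let $\Xi_\pi(\beta)$ be the total value of the extensions of $\pi$ that end in the terminal $\beta$, including $\pi$ itself if it does. Define the *average load* $\bar\xi_\pi=\Xi_\pi/\lambda_\pi$. Here and below, ratios with $\lambda_\pi=0$ are read as $0$. By (L3), $\bar\xi_\pi\le1$. If $\pi$ ends in $Y$, then
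$$d(\Xi_\pi)=\lambda_\pi\,d(Y). \tag{2}$$
This follows by induction from the terminals upward. The induction step is immediate for (L1). For a cut symbol $(p,s,s')$, the potential differences of $\varphi_\pi$ lie in $L_p$ and equal $\lambda_\pi s$ and $\lambda_\pi s'$ on the upper and lower sets. Hence $\sum_\alpha\lambda_{\pi\alpha}d(\alpha)=-\lambda_\pi([s]_p+[s']_p)$.

### 4.4 The sampling tree

Fix a point $x\in Q$. The *sources* are $\star$, the two-sided arcs, and the cut symbols $X$ with $\lambda_X\ge1$. For a source $X$, let $k_X=\max\{1,\lceil\lambda_X\rceil\}$. A context is *admissible* if it starts at a source and contains no further source, except possibly at its end.

Choose an integer $1/\epsilon=\Theta(\log n)$ that is at least twice the number of cut symbols in any context. Then the constant $K$ of Section 3 is $O(\log^4n)$.

The root of the sampling tree is an AND node with children $(X,t)$, for all sources $X$ and all $t\in[k_X]$. The OR node $(X,t)$ continues with probability $\lambda_X/k_X$ to a *context node* for the trivial context $X$. Consider a context node for an admissible context $\pi$ ending in $Y$. We describe its subtree, together with a load that it produces when reached.

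- **$Y$ is a terminal, or $\pi$ is non-trivial and $Y$ is a source.** The node is a leaf with load $\bar\xi_\pi$. It has label $e$ if $Y=(e,+)$ with $e\in E\setminus S_0$. Such a terminal is never a source, since $c(e,-)=0$.

- **Otherwise, if $Y$ is not a cut symbol.** The node picks production $r$ with probability $\lambda_{\pi,r}/\lambda_\pi$. It continues, through an AND node, at context nodes for all one-step extensions through $r$. Its load is the sum of their loads.

- **Otherwise.** Put $k_\pi=k_Y$ if $\pi$ is trivial, and $k_\pi=1$ if not. The only child of the node is the root of the tree from Lemma 8, built for the height function $\varphi_\pi/\lambda_\pi$ with $k=k_\pi$. Its arcs are the available arcs that are not two-sided and whose ends are not identified. Each leaf labeled $\alpha$ is replaced by a context node for $\pi\alpha$. If $\lambda_\pi=0$, we use any height function, and we leave the node childless if there is none.

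  A run determines a cut, and hence a production. The load is the sum of the loads of the nodes reached for the contexts $\pi\alpha$, plus, for every other arc $\alpha$ of the production, the *filler*
$$\frac{\zeta_\alpha\,\bar\xi_{\pi\alpha}+(2/k_\pi)\,\xi^0_\alpha}{\zeta_\alpha+2/k_\pi},\qquad\text{where }\zeta_\alpha=\frac{\lambda_{\pi\alpha}}{\lambda_\pi}.$$

The tree has size $n^{O(\Delta)}$ and depth $D=O(\log^2n)$.

Let $\nu$ be a context node for $\pi$ below $(X,t)$. Let $\omega_\nu$ be the product of $1/k_X$ and the factors $1/n_\alpha$ of the leaves from Lemma 8 on the path to $\nu$. By (L1), (L2), Lemma 8, and the choice of $\epsilon$,
$$\tfrac12\,\omega_\nu\lambda_\pi\le\Pr[\nu]\le\omega_\nu\lambda_\pi. \tag{3}$$
In particular, only contexts of positive value are reached. By (2) and induction, the load of a reached node has the demand of its last symbol.

**Lemma 13.** *This tree satisfies the hypotheses of Lemma 5 with $\kappa=4K$.*

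*Proof.* For the root and the nodes $(X,t)$, let $\ell=1$. For a context node $\nu$ with context $\pi$, and the nodes attached to it, use the following functions on $Q$. The coefficients $\omega_\nu$ and $1/k_X$ are treated as constants.

| Node | Function |
|---|---|
| $\nu$ itself | $\omega_\nu\lambda_\pi$ |
| the AND node of production $r$ | $\omega_\nu\lambda_{\pi,r}$ |
| a node from Lemma 8 with pivots $a^-,a^+$ | $\omega_\nu\big(\varphi_\pi(a^+)-\varphi_\pi(a^-)\big)$ |
| a high node, if $\pi$ is non-trivial | $\omega_\nu\lambda_\pi$ |
| a high node, if $\pi$ is the trivial context $X$ | $1/k_X$ |

Condition (a) follows from (3) and Lemma 8. In the last row, $\lambda_X\ge1$, so the node is reached with probability at least $(\lambda_X/k_X)/(k_XK)\ge1/(2k_XK)$.

For (b), choose $t_X\in[k_X]$ uniformly at random for each source $X$. We assign each occurrence of a symbol in the derivations of the optimal circuits to a context node. All occurrences of a source $X$ go to the child of $(X,t_X)$. Any other occurrence goes one step below the node of its parent. This step follows the production used or, if the parent is a cut symbol, a uniformly random one of the $n_\alpha$ leaves. Such a leaf exists, because the arc $\alpha$ is not two-sided and is separated by a cut.

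Let $\mathcal U$ consist of the assigned nodes and their ancestors. Its labels include $T$. Each context node in $\mathcal U$ has an occurrence assigned to it. An occurrence whose path from its lowest source ancestor is $\pi$ is assigned to a given node $\nu$ for $\pi$ with probability $\omega_\nu$. A union bound over these occurrences proves (b) for the first, second, and fourth rows.

A node in the third row lies in $\mathcal U$ only if some occurrence assigned to $\nu$ uses a cut $w$ with $w(a^+)-w(a^-)=1$. At $x^*$, the number of such occurrences is $\varphi_\pi(a^+)-\varphi_\pi(a^-)$. A node in the last row lies in $\mathcal U$ only if $t_X$ takes one particular value. ∎

### 4.5 Bounding the congestion

**Lemma 14.** *For every constant $C$, there is $\gamma=O(\log^5n)$ with the following property. From a run with output $R$, one can compute a balanced load $\xi$ with $\xi(e,+)\ge1$ for all $e\in R$, and $\xi\le\gamma c$ holds with probability at least $1-n^{-C}$.*

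*Proof.* Let $\xi'$ be the sum of the loads of the reached nodes for trivial contexts. Then $\xi'(e,+)\ge1$ for all $e\in R$. All loads involved vanish on terminals of capacity $0$, so fix a terminal $\beta$ with $c(\beta)\ge1$.

Call an arc of a cographic piece *relevant* if it is $\beta$, or if it leads to a light subtree containing $\beta$. Only relevant arcs contribute load to $\beta$. Each piece has at most six relevant arcs, and only $O(\log n)$ pieces have any. A piece has at most $49$ cut symbols. Hence only $O(\log n)$ cut symbols have relevant arcs, and we call these symbols relevant as well.

*Expectations.* Define the *own load* of a context node to be $\bar\xi_\pi$ for a leaf of the first case, the sum of the fillers for a cut symbol, and zero otherwise. Then $\xi'$ is the sum of the own loads of the reached nodes. By Lemma 8 and (L2), an arc $\alpha$ belongs to the chosen production with probability at most $\zeta_\alpha+2/k_\pi$. Also, $\sum_\alpha\zeta_\alpha\bar\xi_{\pi\alpha}=\bar\xi_\pi$. So the expected own load on $\beta$ of a reached node for $\pi$ is at most
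$$\bar\xi_\pi(\beta)+12/k_\pi, \tag{4}$$
where the second term is present only at non-leaf nodes of relevant cut symbols.

Given that a node for $\pi$ is reached, the nodes below it for an extension $\pi'$ are reached with total probability at most $\lambda_{\pi'}/\lambda_\pi$. A context has at most $\Delta$ prefixes, so $\sum_{\pi'}\Xi_{\pi'}\le\Delta\,\Xi_\pi$. By (4) and (L3), the expected load on $\beta$ of any reached context node is therefore at most
$$B:=\Delta+O(\log n).$$

In a run from the root, the nodes for an admissible context $\pi$ are reached at most $\lambda_\pi$ times in expectation. Each context from $\star$ ends with at most two admissible contexts. Hence the first terms in (4) sum to at most $2\Delta\,\Xi_\star(\beta)\le2\Delta\,c(\beta)$.

For a relevant cut symbol $Y$, the second terms sum to at most $12\lambda_Y/k_Y\le12$ if $Y$ is a source. Otherwise, they sum to at most $12\lambda_Y<12$. Altogether,
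$$\mathbb E\,\xi'(\beta)=O(\Delta)\,c(\beta).$$

*Concentration.* Let $\nu$ be a reachable context node or a node $(X,t)$. Let $Z_\nu$ be its load on $\beta$, given that it is reached. Let $j\le\Delta$ be the largest number of context nodes strictly below $\nu$ on a path. With $\vartheta=1/(18\Delta(B+1))$, we claim that
$$\mathbb E\,e^{\vartheta Z_\nu}\le\exp\big(\vartheta\,(1+1/\Delta)^j\,\mathbb EZ_\nu\big). \tag{5}$$

For $j=0$, the load is deterministic. For $j\ge1$, condition on all random choices between $\nu$ and the next context nodes. Then $Z_\nu$ is a fixed own load of at most $6$, plus independent loads of context nodes, at most six of which can be nonzero. Its conditional mean $M$ is thus at most $6(B+1)$. Put $g=(1+1/\Delta)^{j-1}\le3$, so that $\vartheta gM\le1/\Delta$. By induction, and since $e^s\le1+s+s^2$ on $[0,1]$,
$$\mathbb E\,e^{\vartheta Z_\nu}\le\mathbb E\,e^{\vartheta gM}\le1+(1+1/\Delta)\,\vartheta g\,\mathbb EZ_\nu .$$
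This proves (5).

The nodes $(X,t)$ run independently, so $\mathbb E\,e^{\vartheta\xi'(\beta)}\le\exp(3\vartheta\,\mathbb E\xi'(\beta))$. Markov's inequality and a union bound over the terminals give $\xi'\le O(\Delta^2\log n)\,c$ with probability at least $1-n^{-C}$.

*Balancing.* Define
$$\xi=\xi'+2\Delta\,\Xi_\star-\sum_{X:\ \lambda_X\ge1}\bar\xi_X+\sum_{\alpha:\ \lambda_\alpha<1}\xi^0_{\bar\alpha}.$$
The first sum has one term for each reached node of a trivial context $X$ with $\lambda_X\ge1$. The second has one term for each reached node of a trivial context that is a two-sided arc $\alpha$ with $\lambda_\alpha<1$.

We have $d(\star)=0$, $d(\bar\xi_X)=d(X)$, and $d(\bar\alpha)=-d(\alpha)$. Hence $d(\xi)=0$. Since $k_X\le2\lambda_X$ whenever $\lambda_X\ge1$, the first sum is at most $2\sum_X\Xi_X\le2\Delta\,\Xi_\star$. Thus $\xi\ge\xi'$, and $\xi$ is a balanced load.

Finally, $\Xi_\star\le c$ by (L4). The second sum is $O(\log n)$ on each terminal, because $k_\alpha=1$ for its arcs and only relevant arcs contribute. So $\xi\le O(\Delta^2\log n)\,c$. ∎

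*Proof of Theorem 1.* By Lemmas 5 and 13, we find $O(\log n)$ points of $Q$ in time $n^{O(\log^2n)}$. With high probability, for one of them, a run satisfies
$$f(R)\ge\frac{\mathsf{OPT}}{16\kappa D}=\Omega\Big(\frac{\mathsf{OPT}}{\log^6n}\Big)$$
with probability at least $1/(16\kappa Dn)$. Take $C$ in Lemma 14 so large that $n^{-C}$ is at most half this probability. Among polynomially many runs, one then has both this value and a load of at most $\gamma c$, with high probability. Lemma 10 turns it into a feasible set of value $\Omega(\mathsf{OPT}/\log^{11}n)$. We return the best set found, including $S_0$. ∎

## 5 Hardness of approximation

The oracle lower bound in [3] hides one valuable transversal among sets that meet few columns. We keep this structure, but let the transversal encode a satisfying assignment. List decoding then implements the linear optimization oracle. Dobzinski and Vondrák [11] used list decoding in a related way to make hidden objective functions explicit.

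### 5.1 A family of hard instances

We may assume $\epsilon<1/4$. Let $\psi$ be a CNF formula with $k$ variables. Choose a prime $q\ge k^{1/\epsilon}$ of polynomial size that exceeds a sufficiently large constant. Let $E=\mathbb F_q\times\mathbb F_q$, so that $n=q^2$. The sets $S_i=\{i\}\times\mathbb F_q$ are the *columns*, and $f(F)$ is the number of columns that $F$ meets.

For $a\in\{0,1\}^k$, let $T_a\subseteq E$ be the graph of the polynomial $\sum_{j=1}^ka_jX^{j-1}$. With $\beta=\lceil\sqrt{kq}\rceil+1$, define
$$\mathcal F_\psi=\{F\mid f(F)\le\beta\}\ \cup\ \{F\mid F\subseteq T_a\text{ for some }a\text{ satisfying }\psi\}.$$
This family is down-closed and is specified by $\psi$. Since $\beta\ge k$, membership can be tested by interpolation.

### 5.2 Proof of Theorem 3

The optimal value is $q$ if $\psi$ is satisfiable, and $\beta$ otherwise. We have $\beta/q\le3\sqrt{k/q}<n^{-1/4+\epsilon}$, which gives the hardness claim.

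It remains to maximize a linear function $w$ over $\mathcal F_\psi$. By down-closedness, we may assume $w\ge0$. Let $W$ be the total weight of the $\beta$ heaviest columns, and let $\tau$ be the weight of the lightest of these. If $\tau=0$, their union is optimal. Otherwise, it suffices to list all $a$ with $w(T_a)>W$.

For $e\in S_i$, put $w'(e)=w(e)/\max\{w(S_i),\tau\}$. Each column has $w'$-weight at most $1$, and
$$w(e)\le\tau w'(e)+\max\{w(S_i)-\tau,0\}.$$
Summing over $T_a$ gives $w(T_a)\le\tau w'(T_a)+W-\beta\tau$. Thus $w(T_a)>W$ implies $w'(T_a)>\beta$. The integer weights $m(e)=\lfloor qw'(e)\rfloor$ then satisfy
$$m(T_a)>q(\beta-1)\ge\sqrt{kq^3}\ge\Big(k\sum_{e\in E}m(e)^2\Big)^{1/2}.$$

The weighted decoding algorithm of Guruswami and Sudan [18] lists all polynomials of degree at most $k$ whose graph has weight greater than the right-hand side. It runs in time polynomial in $q$ and $\sum_em(e)\le q^2$. We keep the polynomials that encode satisfying assignments, and return the heaviest among their graphs and the union of the $\beta$ heaviest columns. ∎

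## 6 Conclusion

Monotone submodular maximization has a polylogarithmic approximation over every totally unimodular system. In contrast, efficient linear optimization by itself can coexist with polynomial hardness, even for explicit down-closed families.

Several questions remain. The algorithm of Theorem 1 is quasi-polynomial, and we do not know whether polynomial time is possible in this generality. Its ratio is also far from the nearly logarithmic hardness of [7]. Corollary 9 covers the stable sets of comparability graphs, and an extension to all perfect graphs would be of interest. Finally, the optimal exponent in Theorem 3 lies between $1/4$ and $1/2$.

## Appendix A. Signed decomposition of regular spaces

We prove Lemma 11. Let $M$ be the regular matroid whose circuits are the supports of the circuit vectors of $L$. A *cycle* is a disjoint union of circuits. We use Seymour's theorem [25] as refined by Dinitz and Kortsarz [10]; see [13, Section 3] for this formulation.

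> One can compute in polynomial time a tree of matroids $M_p$, each of which is graphic, cographic, or obtained from $R_{10}$ by deleting elements and adding parallel ones. Non-adjacent matroids are disjoint. Adjacent ones share zero, one, or three elements, and three shared elements form a circuit of both. The cycles of $M$ are exactly the sets obtained by choosing cycles $C_p$ of the $M_p$ that agree on shared elements, taking their union, and deleting the shared elements.

The graphs can be computed as well, and we make them connected by identifying vertices of different components. Matroids derived from $R_{10}$ have rank at most five, so their circuits have at most six elements.

Represent each $M_p$ by a regular space $L_p$. The shared sets of a piece are pairwise disjoint. We can therefore change signs of coordinates so that $L_p$ contains the characteristic vector $\chi^Z$ of each of its shared triangles $Z$. Let $L'$ be the space of restrictions described in the third property of Lemma 11.

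**Claim.** *For every nonzero $z\in L'$, there is a simple vector whose restriction to $[n]$ is nonzero and conformal to $z$.*

*Proof.* Choose an extension $\hat z$ of $z$. By adding multiples of the vectors $\chi^Z$, we may assume that the three entries on each shared triangle $Z$ have median zero.

Let $v\in L_p$ be a circuit vector conformal to $\hat z$. We show that $v$ has at most one nonzero entry on $Z$. Otherwise, its entries there are $(1,-1,0)$ in some order. The vectors of $L_p$ supported on $\operatorname{supp}(v)\cup Z$ form a two-dimensional space, spanned by $v$ and $\chi^Z$. So $v+\chi^Z$ has minimal support. But it has entries $(2,0,1)$ on $Z$, which contradicts regularity.

Now start with a circuit vector of one piece that is conformal to $\hat z$ and nonzero on some coordinate in $[n]$. Whenever a chosen vector is nonzero on an element shared with a new piece, choose a conformal circuit vector of that piece through this element. The two vectors agree on the shared set. As the pieces form a tree, the chosen vectors combine into a simple vector. ∎

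By the claim, every nonzero vector of minimal support in $L'$ is a multiple of a $\{0,\pm1\}$-vector whose support is a cycle of $M$. In particular, $L'$ is regular.

Conversely, let $C$ be a circuit of $M$, with corresponding cycles $C_p$. If these meet a shared triangle $Z$ in two or three elements, replace both adjacent cycles by their symmetric differences with $Z$. They then meet each shared set in at most one element. Starting from an element of $C$, choose circuits inside the sets $C_p$ and extend across the tree as above, matching signs on each shared element used. This gives a nonzero vector of $L'$ supported in $C$.

Hence $L$ and $L'$ have the same matroid. A regular space is determined by its matroid up to sign changes of coordinates [21]. These sign changes can be found in polynomial time by comparing the fundamental circuits of a common basis. Applying them to the unshared elements of the pieces gives $L'=L$, which proves the first three properties of Lemma 11.

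For the fourth, apply the claim to a circuit vector $z$ of $L$. By the minimality of its support, the resulting simple vector restricts to $z$. ∎
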